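\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Fp}{\mathbb F_p}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\UU}{\mathbb U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dlog}{dlog}

\title[Massey vanishing and kernel unipotent conjectures]{Counterexamples to the Massey vanishing conjecture and the kernel unipotent conjecture}
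\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove two conjectures of Min\'a\v c and T\^an on absolute Galois groups. For every odd prime $p$, the $(p+1)$-fold Massey product of Kummer classes
$\langle (1-x)(1-xy^p),x,\dots,x\rangle$
in the mod $p$ Galois cohomology of $\CC(x,y)$ is defined but does not contain zero. For every prime $p$ and every $n\ge5$, the $n$th term of the $p$-Zassenhaus filtration of the absolute Galois group of $\CC(x,y)$ is strictly smaller than the intersection of the kernels of its $n$-dimensional unipotent representations over $\Fp$.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime, $F$ a field and $G_F$ its absolute Galois group. If $F$ contains a primitive $p$th root of unity $\zeta$, each $a\in F^\times$ has a Kummer character $\chi_a\in H^1(G_F,\Fp)$, given by $g(a^{1/p})=\zeta^{\chi_a(g)}a^{1/p}$. Let $\UU_n$ be the group of unipotent upper triangular $n\times n$ matrices.

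In the search for properties that distinguish absolute Galois groups among profinite groups, Min\'a\v c and T\^an proposed two conjectures on homomorphisms $G_F\to\UU_n(\Fp)$ \cite{MT17,MT15,MT16}. We show that both are false. Homomorphisms of profinite groups are always assumed continuous.

\subsection{Massey products}
Let $n\ge3$ and $\chi_1,\dots,\chi_n\in H^1(G_F,\Fp)$. The Massey product $\langle\chi_1,\dots,\chi_n\rangle$ is a subset of $H^2(G_F,\Fp)$. It is \emph{defined} if it is nonempty, and it \emph{vanishes} if it contains $0$. Let $Z$ be the centre of $\UU_{n+1}(\Fp)$, which consists of the matrices that differ from the identity only in the upper right corner. By Dwyer's theorem \cite{Dw}:
\begin{itemize}
\item the product is defined if and only if some homomorphism $G_F\to\UU_{n+1}(\Fp)/Z$ has superdiagonal $(\chi_1,\dots,\chi_n)$;
\item it vanishes if and only if some homomorphism $G_F\to\UU_{n+1}(\Fp)$ has this superdiagonal.
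\end{itemize}
The \emph{Massey vanishing conjecture} asserts that every such product which is defined vanishes.

The conjecture grew out of work of Hopkins and Wickelgren \cite{HoW}. For arbitrary fields it was proved for $n=3$ by Matzri \cite{Ma}, Efrat--Matzri \cite{EMa} and Min\'a\v c--T\^an \cite{MT17,MT16}, and for $n=4$, $p=2$ by Merkurjev--Scavia \cite{MS4}. Harpaz and Wittenberg \cite{HaW} proved it for number fields and all $n$ and $p$, after the case $n=4$, $p=2$ in \cite{GMT}. Further classes of fields are treated in \cite{PS,Qu}. A stronger statement, that the product vanishes as soon as all $\chi_i\cup\chi_{i+1}$ vanish, is false by examples of Harpaz--Wittenberg \cite[Example A.15]{GMT} and Merkurjev--Scavia \cite{MSnf}. In those examples the product is not defined. The conjecture itself has remained open; see \cite[\S1]{Sca}.

\begin{mainthm}\label{A}
Let $p$ be an odd prime and let $k$ be a field of characteristic $0$ containing a primitive $p$th root of unity. Put $F=k(x,y)$ and $a=(1-x)(1-xy^p)$. Then the $(p+1)$-fold Massey product
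\[
\langle\chi_a,\underbrace{\chi_x,\dots,\chi_x}_{p}\rangle\subseteq H^2(G_F,\Fp)
\]
is defined and does not vanish.
\end{mainthm}

For $p=3$ this is a fourfold product, the shortest length at which a counterexample can exist.

\subsection{Kernels of unipotent representations}
The $p$-Zassenhaus filtration of a profinite group $G$ is the sequence of closed subgroups defined by $G_{(1)}=G$ and
\[
G_{(n)}=G_{(\lceil n/p\rceil)}^p\prod_{i+j=n}[G_{(i)},G_{(j)}].
\]
Every homomorphism $G\to\UU_n(\Fp)$ kills $G_{(n)}$. The \emph{kernel $n$-unipotent conjecture} \cite{MT17,MT15} asserts that, if $F$ contains a primitive $p$th root of unity and $G=G_F$, then
\begin{equation}\label{kuc}
G_{(n)}=\bigcap_{\rho\colon G\to\UU_n(\Fp)}\ker\rho .
\end{equation}
It is equivalent to state this for the maximal pro-$p$ quotient $G_F(p)$; see \cite[\S9]{Ef21}.

The case $n=3$ is due to Min\'a\v c--Spira \cite{MSp} and Efrat--Min\'a\v c \cite{EMi}. The conjecture holds for all $n$ when $G_F(p)$ is free \cite{Ef14}, and when $p$ is odd and $F$ is $p$-rigid \cite{MT15}. For the known cases of Demushkin groups see the introduction of \cite{MTT}. Efrat \cite{Ef21} derived the results for $n=3$ from a general cohomological transfer theorem, and observed that this theorem cannot yield further cases of the conjecture.

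\begin{mainthm}\label{B}
Let $G$ be the absolute Galois group of $\CC(x,y)$. Then \eqref{kuc} fails for every prime $p$ and every $n\ge5$.
\end{mainthm}

Both conjectures hold for fields of cohomological dimension at most $1$. So $\CC(x,y)$ has the smallest possible cohomological dimension. We do not settle Massey vanishing for $p=2$ and $n\ge5$, or for odd $p$ and $n\ne3,p+1$. Nor do we settle the kernel conjecture for $n=4$.

\subsection{Method}
Both proofs use a valuation of residue characteristic $p$. For Theorem~\ref{A}, the difficulty is to control \emph{all} representations with the given superdiagonal. We attach to such a representation its $(\varphi,\Gamma)$-module, in the sense of Fontaine \cite{Fo}, and choose a basis in which the matrices satisfy uniform valuation bounds. A $q$-analogue of the $p$-curvature then yields a differential equation over the residue field. This equation forces an identity that involves $a$ alone, and our $a$ violates it. The only deep input is the tilting equivalence for perfectoid fields \cite{Sch,KL}.

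The proof of Theorem~\ref{B}, in \S\ref{secB}, is independent of this and uses the Merkurjev--Suslin theorem. It was suggested by the fact that multiple polylogarithms of weight $4$ do not all reduce to classical ones \cite{Go}.

Valuations of residue characteristic $p$ on $\CC(x,y)$ were used earlier, for linkage problems, by Chapman--Tignol \cite{CT} and Chapman \cite{Ch}. The appearance of logarithmic differentials in the Galois cohomology of such valued fields goes back to Kato and Bloch--Kato \cite{BK}.

\section{Reduction of Theorem \ref{A} to a local obstruction}\label{secred}

In \S\S\ref{secred}--\ref{secproof}, $p$ is odd and $n=p+1$. Rows and columns of matrices of size $n+1$ are indexed by $0,\dots,n$.

\begin{lem}\label{defined}
The Massey product in Theorem~\ref{A} is defined.
\end{lem}

\begin{proof}
Let $F'=F(x^{1/p})$ and let $J$ be the unipotent Jordan block of size $p$. Let $g\in G_F$ act on $V=\Fp^p$ by $J^{\chi_x(g)}$. Both $V$ and its dual $V^\vee$ are isomorphic to $\Fp[\Gal(F'/F)]$. The last coordinate $V\to\Fp$ and the first coordinate $V^\vee\to\Fp$ are nonzero equivariant maps. By Shapiro's lemma, the maps they induce on $H^1$ are nonzero multiples of the corestriction from $F'$ to $F$. Hence their images consist of the Kummer characters of norms from $F'$. Now
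\[
x=N_{F'/F}(x^{1/p}),\qquad a=N_{F'/F}\bigl((1-x^{1/p})(1-yx^{1/p})\bigr).
\]
So there are homomorphisms $G_F\to\UU_{p+1}(\Fp)$ of the forms
\[
\begin{pmatrix}1&*\\0&J^{\chi_x}\end{pmatrix},\qquad
\begin{pmatrix}J^{\chi_x}&*\\0&1\end{pmatrix},
\]
with superdiagonals $(\chi_a,\chi_x,\dots,\chi_x)$ and $(\chi_x,\dots,\chi_x)$. Place them in the upper left and lower right of a matrix of size $p+2$. They agree on the overlap, and so define a homomorphism $G_F\to\UU_{p+2}(\Fp)/Z$.
\end{proof}

Let $\cF$ be the completion of $\CC_p(x,y)$ for the Gauss valuation. Its residue field is
\[
K=\kappa(s,t),\qquad \kappa=\overline{\mathbb F}_p,
\]
where $t$ and $s$ are the residues of $x$ and $y$. A bar denotes reduction to the residue field. Put
\[
\partial_t=t\frac{\partial}{\partial t},\qquad
\partial_s=s\frac{\partial}{\partial s},\qquad
\sigma=s^p,\qquad L=\ker\partial_s=\kappa(\sigma,t).
\]
The field $L$ has the two commuting derivations $\partial_t$ and
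\[
\delta=\sigma\frac{\partial}{\partial\sigma}.
\]
We have $L=\bigoplus_{e=0}^{p-1}K^pt^e$. On the $e$th summand $\partial_t$ is multiplication by $e$, and $\delta$ preserves each summand.

\begin{thm}\label{local}
Let $a$ be a unit of the valuation ring of $\cF$ with $\bar a\in L$. Write
\[
f=\frac{\partial_t\bar a}{\bar a}=\sum_{e=0}^{p-1}f_e,\qquad f_e\in K^pt^e,
\]
and suppose that $f_1,\dots,f_{p-1}$ are nonzero. If there is a homomorphism $\rho\colon G_{\cF}\to\UU_{p+2}(\Fp)$ with superdiagonal $(\chi_a,\chi_x,\dots,\chi_x)$, then
\begin{equation}\label{obstruction}
\sum_{e=1}^{p-1}\frac1{e^2}\,\frac{\delta f_e}{f_e}=0 .
\end{equation}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{A}, assuming Theorem~\ref{local}]
The product is defined by Lemma~\ref{defined}. Suppose that it vanishes over $k(x,y)$. Then it vanishes over $k_0(x,y)$ for some finitely generated subfield $k_0\subseteq k$ containing $\zeta$. Embedding $k_0$ in $\CC_p$, we see that it vanishes over $\cF$.

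Here $\bar a=(1-t)(1-\sigma t)$, so $f=-t/(1-t)-\sigma t/(1-\sigma t)$. For $1\le e\le p-1$ this gives
\[
f_e=-t^e\Bigl(\frac1{1-t^p}+\frac{\sigma^e}{1-\sigma^pt^p}\Bigr)
=-\frac{t^e(w+\sigma^e)}{1-\sigma^pt^p},
\qquad\text{where } w=\frac{1-\sigma^pt^p}{1-t^p}.
\]
The element $w$ is transcendental over $\kappa(\sigma)$. In particular $f_e\ne0$. Since $\delta$ kills $t$, $\sigma^p$ and $w$, the left side of \eqref{obstruction} equals
\[
\sum_{e=1}^{p-1}\frac{e^{-1}\sigma^e}{w+\sigma^e}.
\]
As a rational function of $w$ over $\kappa(\sigma)$, this has $p-1$ distinct poles. It is therefore nonzero, contradicting Theorem~\ref{local}.
\end{proof}

\begin{rem}
For $a=1-xy^p$ the left side of \eqref{obstruction} is $\sum e^{-1}=0$. This is as it should be. With $z=xy^p$ we have $\chi_z=\chi_x$, and $1-z$ is a norm from $\cF(z^{1/p^2})$, so the corresponding product vanishes.
\end{rem}

\section{Passage to characteristic $p$}

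\subsection{Tilting}
Let $\overline\cF$ be an algebraic closure of $\cF$, let $\Omega$ be its completion, and put $G=\Gal(\overline\cF/\cF)$. Normalize the valuation by
\[
v(p)=1-\frac1p,\qquad\text{so that}\qquad v(\zeta-1)=\frac1p .
\]
We use the following facts from \cite[\S3]{Sch}. The tilt $\Omega^\flat=\varprojlim_{z\mapsto z^p}\Omega$ is a complete algebraically closed valued field of characteristic $p$, on which $G$ acts. The first projection $\Omega^\flat\to\Omega$, $z\mapsto z^\sharp$, is surjective, multiplicative and $G$-equivariant, and it preserves valuations. It is additive modulo $p$ on the valuation ring, and it identifies the residue fields.

We write $\cO$ with a subscript for a valuation ring, and $\fm$ for the set of elements of positive valuation in $\Omega$ or in $\Omega^\flat$. Since $p$ is odd, $v(p)>1/p$. By multiplicativity,
\begin{equation}\label{additive}
\text{$z\mapsto z^\sharp$ is additive modulo $\fm$ on elements of valuation $\ge-1/p$.}
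\end{equation}

Choose compatible systems of $p$-power roots, and define elements of $\Omega^\flat$ by
\[
q=(1,\zeta,\zeta_{p^2},\dots),\qquad t=(x,x^{1/p},\dots),\qquad s=(y,y^{1/p},\dots),\qquad h=q-1 .
\]
Then $v(h)=1$. The residues of $s$ and $t$ are the elements of $K$ with the same names. Fix a homomorphism $\QQ\to(\CC_p^\flat)^\times$, $\mu\mapsto h^\mu$, sending $1$ to $h$. The elements $h^\mu$ are fixed by $G$.

Let $E$ be the closure of $\CC_p^\flat(s,t)$ in $\Omega^\flat$. The residues of $s,t$ are algebraically independent over $\kappa$, so $E$ is the Gauss completion of $\CC_p^\flat(s,t)$. It has value group $\QQ$ and residue field $K$.

Let $\cF_j=\cF(x^{1/p^j},y^{1/p^j})$, $\cF_\infty=\bigcup_j\cF_j$ and $H=\Gal(\overline\cF/\cF_\infty)$. The group $\Gamma=G/H\cong\ZZ_p^2$ acts on $E$. It has topological generators $\gamma_s,\gamma_t$ with
\[
\gamma_s(s)=qs,\quad\gamma_s(t)=t,\qquad\gamma_t(s)=s,\quad\gamma_t(t)=qt .
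\]
The fields $\cF_j$ and $E^{1/p^j}$ are the Gauss completions of $\CC_p(x^{1/p^j},y^{1/p^j})$ and $\CC_p^\flat(t^{1/p^j},s^{1/p^j})$. In each, the valuation ring is the closure of the set of quotients of two polynomials with integral coefficients, the denominator having valuation $0$. Therefore
\begin{equation}\label{sameimage}
\text{$\cO_{\cF_j}$ and $(\cO_{E^{1/p^j}})^\sharp$ have the same image in $\cO_\Omega/p$.}
\end{equation}
It follows that the completion of $\cF_\infty$ is a perfectoid field whose tilt is the completion of $\bigcup_jE^{1/p^j}$.

The tilting theorem \cite[Theorem 3.7]{Sch} says that tilting is a degree-preserving equivalence between the finite extensions of a perfectoid field and those of its tilt. Absolute Galois groups are unchanged by purely inseparable extensions and by completion of henselian fields of rank one. So, if $E^\sep$ is the separable closure of $E$ in $\Omega^\flat$, the action of $G$ on $E^\sep$ restricts to an isomorphism
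\begin{equation}\label{tilt}
H\xrightarrow{\ \sim\ }\Gal(E^\sep/E).
\end{equation}

\subsection{The action of $\Gamma$ on $E$}
For $*\in\{s,t\}$ and $z\in\cO_E$,
\begin{equation}\label{first}
h^{-1}(\gamma_*z-z)\ \text{ lies in $\cO_E$ and has residue }\ \partial_*\bar z .
\end{equation}
This is clear for polynomials, since $q^i\equiv1+ih\pmod{h^2}$. It extends to quotients and then to limits.

Let $E^p$ be the subfield of $p$th powers. It contains $\CC_p^\flat$. We have
\begin{equation}\label{decomp}
E=\bigoplus_{0\le i,j<p}E^p\,s^it^j,
\end{equation}
and the valuation of an element is the minimum of the valuations of its components. Indeed, the residues of these monomials are linearly independent over $K^p$, and the right side is a complete subfield containing $\CC_p^\flat(s,t)$.

Put $E'=E^p(t)$, the Gauss completion of $\CC_p^\flat(s^p,t)$. Its residue field is $L$, and
\begin{equation}\label{decomps}
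\cO_E=\bigoplus_{b=0}^{p-1}s^b\cO_{E'} .
\end{equation}
Each summand is stable under $\gamma_s$. As $\gamma_s(s^p)=(1+h^p)s^p$, the argument for \eqref{first} shows that for $z\in\cO_{E'}$,
\begin{equation}\label{second}
h^{-p}(\gamma_sz-z)\ \text{ lies in $\cO_{E'}$ and has residue }\ \delta\bar z .
\end{equation}

\subsection{Kummer characters}

\begin{lem}\label{kummer}
Let $a\in\cO_\cF^\times$. There is $\xi\in E^\sep$ with $\xi^p-\xi\in h^{-1}\cO_E$ such that the element
\[
\chi_a(g)+g(\xi)-\xi
\]
is zero for $g\in H$, and is integral with residue $\partial_*\bar a/\bar a$ when $g\in G$ lifts $\gamma_*$, for $*\in\{s,t\}$.
\end{lem}

\begin{proof}
By \eqref{sameimage} there is $\beta\in\cO_{\cF_1}^\times$ with $\beta^p\equiv a\pmod p$. Put $\varpi=\zeta-1$ and write $a^{1/p}/\beta=1+\varpi z$. Then $(\varpi z)^p\equiv0\pmod p$. Hence $v(\varpi z)\ge v(p)/p>0$ and $v(z)\ge-1/p^2$. Let
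\[
c=\frac{a/\beta^p-1}{\varpi^p}
=z^p+\frac{p}{\varpi^{p-1}}\,z+\sum_{i=2}^{p-1}\binom pi\varpi^{i-p}z^i .
\]
Then $c\in\cF_1$ and $v(c)\ge-1/p$. We have $p/\varpi^{p-1}\equiv-1\pmod\varpi$, and the $i$th term of the sum has valuation at least $(i-1)/p-i/p^2>0$. Thus
\begin{equation}\label{k1}
z^p-z\equiv c\pmod\fm .
\end{equation}

Let $g$ lie in $H$ or lift $\gamma_*$, and write $g(\beta)/\beta=1+\varpi d_g$. If $g\in H$, then $d_g=0$. If $g$ lifts $\gamma_*$, then $g$ multiplies one of $x^{1/p},y^{1/p}$ by $1+\varpi$ and fixes the other. As in \eqref{first}, $d_g$ is then integral and its residue is the corresponding logarithmic derivative of $\bar\beta$. Since $\bar\beta^p=\bar a$, this means that $\bar d_g^{\,p}=\partial_*\bar a/\bar a$. In either case, the equation
\[
1+\varpi g(z)=\zeta^{\chi_a(g)}(1+\varpi d_g)^{-1}(1+\varpi z)
\]
gives
\begin{equation}\label{k2}
g(z)-z\equiv\chi_a(g)-d_g\pmod\fm .
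\end{equation}

Choose $z_1\in\Omega^\flat$ with $z_1^\sharp=z$. By \eqref{sameimage} and the inequality $v(p)>1/p$, there is $c_1\in E^{1/p}$ with $c_1^\sharp\equiv c\pmod\fm$. By \eqref{additive}, \eqref{k1} and \eqref{k2}, the element $\eta=z_1^p-z_1-c_1$ lies in $\fm$, and $g(z_1)-z_1$ is integral with residue $\chi_a(g)-\bar d_g$. Add $\eta+\eta^p+\eta^{p^2}+\cdots$ to $z_1$. This preserves the last property and achieves $z_1^p-z_1=c_1$.

Put $\xi=-z_1^p$. Then $\xi^p-\xi=-c_1^p\in h^{-1}\cO_E$, and $\chi_a(g)+g(\xi)-\xi$ is integral with residue $\bar d_g^{\,p}$. If $g\in H$, this element lies in $\Fp$ and has residue $0$, so it is $0$.
\end{proof}

\section{A basis with uniform bounds}

From now on let $a$, $f$ and $\rho$ be as in Theorem~\ref{local}. Let $\varphi$ be the $p$th power map, applied to matrices entry by entry.

\begin{prop}\label{normal}
There are matrices $\Phi,A_s,A_t\in\UU_{n+1}(E)$ with the following properties.
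\begin{enumerate}
\item[(a)] $A_*\gamma_*(\Phi)=\Phi\,\varphi(A_*)$ for $*\in\{s,t\}$, and $A_s\gamma_s(A_t)=A_t\gamma_t(A_s)$.
\item[(b)] For $1\le i<n$, we have $\Phi_{i,i+1}=0$, $(A_s)_{i,i+1}=0$ and $(A_t)_{i,i+1}=1$. The entries $(A_s)_{01}$ and $(A_t)_{01}$ are integral, with residues $0$ and $f$.
\item[(c)] If $l=j-i\ge1$, then $v(\Phi_{ij})\ge-l$ and $v((A_*)_{ij})\ge(1-l)/p$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{tilt} and the additive form of Hilbert's Theorem 90, $H^1(H,\UU_{n+1}(E^\sep))$ is trivial. So there is $M\in\UU_{n+1}(E^\sep)$ with $\rho(g)g(M)=M$ for all $g\in H$. We are free to multiply $M$ on the right by any element of $\UU_{n+1}(E)$. Put
\[
\Phi=M^{-1}\varphi(M),\qquad A(g)=M^{-1}\rho(g)g(M)\quad(g\in G).
\]
Since $\varphi$ fixes $\rho(g)$ and commutes with $G$,
\[
A(gg')=A(g)\,g(A(g')),\qquad A(g)\,g(\Phi)=\Phi\,\varphi(A(g)).
\]
Moreover $A(g)=1$ for $g$ in the normal subgroup $H$. Hence $A(g)$ depends only on the image of $g$ in $\Gamma$, and $\Phi$ and $A(g)$ are fixed by $H$. Their entries therefore lie in $E$. With $A_*=A(\gamma_*)$ we obtain (a).

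We have
\[
\Phi_{i,i+1}=M_{i,i+1}^p-M_{i,i+1},\qquad
A(g)_{i,i+1}=\rho(g)_{i,i+1}+g(M_{i,i+1})-M_{i,i+1}.
\]
Since $\chi_x$ is trivial on $H$, the entries $M_{i,i+1}$ with $i\ge1$ lie in $E$. So does $M_{01}-\xi$, where $\xi$ is given by Lemma~\ref{kummer}. We may therefore choose $M$ with superdiagonal $(\xi,0,\dots,0)$. As $\partial_s\bar a=0$, this gives (b), and also (c) for $l=1$.

Let $l\ge2$ and suppose that (c) holds at all distances less than $l$ from the diagonal. Fix $(i,j)$ with $j-i=l$. Multiplying $M$ on the right by the elementary matrix with entry $-z$ at $(i,j)$ replaces $\Phi_{ij}$ by $\Phi_{ij}-z^p+z$. Among the entries of $\Phi$ and $A_*$ at distance at most $l$, only those at $(i,j)$ change. Take for $z^p$ the $E^p$-component of $\Phi_{ij}$ in \eqref{decomp}. The new $E^p$-component is that of $z$, so its valuation is at least $v(z^p)/p$. After finitely many such steps, the $E^p$-component of $\Phi_{ij}$ has valuation at least $-1$.

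By the induction hypothesis, for $i<k<j$ both $(A_*)_{ik}\gamma_*(\Phi_{kj})$ and $\Phi_{ik}(A_*)_{kj}^p$ have valuation at least $1-l$. So the $(i,j)$ entry of the first equation in (a) gives
\begin{equation}\label{entry}
\gamma_*(\Phi_{ij})-\Phi_{ij}\equiv(A_*)_{ij}^p-(A_*)_{ij}\pmod{h^{1-l}\cO_E}.
\end{equation}

Suppose that $v(\Phi_{ij})=-\mu<-l$. The residue $u$ of $h^\mu\Phi_{ij}$ is then a nonzero element of
\[
K^+=\bigoplus_{\substack{0\le b,e<p\\(b,e)\ne(0,0)}}K^ps^bt^e .
\]
For at least one $*\in\{s,t\}$, the element $\partial_*u\in K^+$ is nonzero. By \eqref{first}, the left side of \eqref{entry} has valuation $1-\mu<1-l<0$. Hence $(A_*)_{ij}$ has negative valuation, and $\partial_*u$ is the residue of $h^{\mu-1}(A_*)_{ij}^p$. This residue lies in $K^p$, whereas $K^p\cap K^+=0$. This is a contradiction.

Thus $v(\Phi_{ij})\ge-l$. Now \eqref{first} and \eqref{entry} give $v\bigl((A_*)_{ij}^p-(A_*)_{ij}\bigr)\ge1-l$, and so $v((A_*)_{ij})\ge(1-l)/p$. Treating each entry at distance $l$ in turn completes the induction.
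\end{proof}

\section{Proof of Theorem \ref{local}}\label{secproof}

Let $\Delta=\operatorname{diag}(1,h,\dots,h^n)$. For $*\in\{s,t\}$ put
\[
U=\Delta^{-1}\Phi\Delta,\qquad B_*=\Delta^{-1}\varphi(A_*)\Delta,\qquad C_*=\Delta^{-1}A_*\Delta .
\]
This conjugation multiplies the $(i,j)$ entry by $h^{j-i}$. By Proposition~\ref{normal}, $U\in\UU_{n+1}(\cO_E)$ and
\begin{align}
C_*\gamma_*(U)&=UB_*,\label{CU}\\
B_s\gamma_s(B_t)&=B_t\gamma_t(B_s),\label{BB}\\
(C_*)_{ij}^{\,p}&=h^{(p-1)(j-i)}(B_*)_{ij}.\label{CB}
\end{align}
The entries of $B_*-1$ lie in $E^p$ and have valuation at least $1$. Define the valuation of a matrix to be the least valuation of an entry, and write
\[
r=\min\{p,\ v(B_s-1)\},\qquad B_s=1+h^rX,\qquad B_t=1+h\Theta .
\]
Then $1\le r\le p$. The matrices $X$ and $\Theta$ are strictly upper triangular, and their entries are $p$th powers of elements of $\cO_E$. By definition,
\begin{equation}\label{nonzero}
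\bar X\ne0\quad\text{if }r<p .
\end{equation}
Put $\eps=1$ if $r=p$, and $\eps=0$ if $r<p$. Let $N$ be the matrix over $L$ with superdiagonal $(f,1,\dots,1)$ and all other entries zero.

\subsection*{Step 1: $r>1$, and $\bar U$ has entries in $L$}
An entry of $C_*$ at distance $l\ge2$ from the diagonal has valuation at least $l+(1-l)/p>1$. By Proposition~\ref{normal}(b), the matrices $h^{-1}(C_t-1)$ and $h^{-1}(C_s-1)$ are therefore integral, with residues $N$ and $0$. Subtract $U$ from both sides of \eqref{CU}, divide by $h$ and reduce. By \eqref{first},
\begin{equation}\label{reduced}
\partial_t\bar U+N\bar U=\bar U\bar\Theta,\qquad
\partial_s\bar U=\bar U\cdot\overline{h^{r-1}X}.
\end{equation}
Suppose that $r=1$. As $\partial_s\bar X=0$, we get $\partial_s^j\bar U=\bar U\bar X^j$ for all $j$. Since $\partial_s^p=\partial_s$, the $p$th power of the matrix $\bar X$ equals $\bar X$. But $\bar X$ is nilpotent, so $\bar X=0$, contrary to \eqref{nonzero}. Hence $r>1$ and $\partial_s\bar U=0$.

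\subsection*{Step 2: two commuting operators}
The entries of $X$ are $p$th powers, so $v(\gamma_t(B_s)-B_s)\ge r+p$ by \eqref{first}. By \eqref{second}, the matrix $h^{-p-1}(\gamma_s(B_t)-B_t)$ is integral with residue $\delta\bar\Theta$. Dividing the difference of the two sides of \eqref{BB} by $h^{r+1}$ and reducing, we obtain
\[
[\bar X,\bar\Theta]+\eps\,\delta\bar\Theta=0 .
\]
Since $\partial_t\bar X=0$, this says that the operators $\eps\delta+\bar X$ and $\partial_t+\bar\Theta$ on $L^{n+1}$ commute. Conjugate both by $\bar U$. By \eqref{reduced}, the second becomes $\partial_t+N$. The first becomes $\eps\delta+Y$, where
\begin{equation}\label{Y}
Y=\bar U\bar X\bar U^{-1}-\eps\,\delta(\bar U)\bar U^{-1}
\end{equation}
is a strictly upper triangular matrix over $L$. Consequently
\begin{equation}\label{lax}
\partial_tY+NY-YN=\eps\,\delta N .
\end{equation}

\subsection*{Step 3: $Y_{0n}=0$}
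Define $\CC_p^\flat$-linear operators on column vectors $w\in E^{n+1}$ by
\[
Tw=C_s\gamma_s(w),\qquad Sw=B_s\gamma_s(w).
\]
By \eqref{CU}, $T=USU^{-1}$. Let
\[
P(z)=\prod_{i=0}^{p-1}(z-q^i).
\]
We compute the leading term of $P(S)$, and then estimate the corner of $P(T)$.

By \eqref{second}, on $\cO_{E'}^{n+1}$ we have $S=1+h^rD$, where $D$ preserves $\cO_{E'}^{n+1}$ and reduces to $\eps\delta+\bar X$. For $w\in\cO_{E'}^{n+1}$ and $0\le b<p$,
\[
P(S)(s^bw)=s^b\prod_{i=0}^{p-1}\bigl(q^b-q^i+q^bh^rD\bigr)\,w .
\]
The factor with $i=b$ is $q^bh^rD$. Since $r>1$, each other factor is $h$ times an operator on $\cO_{E'}^{n+1}$ that reduces to multiplication by $b-i$. Also $\prod_{i\ne b}(b-i)=-1$ in $\Fp$. Thus $h^{-(p-1+r)}P(S)(s^bw)$ is integral, with residue $-s^b(\eps\delta+\bar X)\bar w$. By \eqref{decomps}, the operator $h^{-(p-1+r)}P(S)$ preserves $\cO_E^{n+1}$, and its reduction acts on $L^{n+1}\subset K^{n+1}$ as $-(\eps\delta+\bar X)$.

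Now conjugate by $U$, recalling that $\bar U$ has entries in $L$. For the last standard basis vector $\mathbf e_n$ we find that
\begin{equation}\label{lead}
h^{-(p-1+r)}P(T)\mathbf e_n\ \text{ is integral, with residue }\ -Y\mathbf e_n .
\end{equation}

On the other hand, regard $T-q^i$ as an upper triangular matrix of operators on $E$. Its diagonal entries $\gamma_s-q^i$ raise valuations by at least $1\ge r/p$. By \eqref{CB}, an entry at distance $l\ge1$ from the diagonal raises valuations by at least $(r+(p-1)l)/p$. So this bound holds for every $l\ge0$. The $(0,n)$ entry of $P(T)$ is a sum of products of $p$ such entries whose distances add up to $n$. It therefore raises valuations by at least
\[
r+\frac{(p-1)n}{p}>r+p-1,
\]
since $n=p+1$. Comparing with \eqref{lead} gives $Y_{0n}=0$.

\subsection*{Step 4: a differential equation for $f$}
Let $Y'$ and $N'$ be obtained from $Y$ and $N$ by deleting row and column $0$. Then $N'$ is a nilpotent Jordan block of size $p+1$, and \eqref{lax} gives $\partial_tY'=-(\ad N')Y'$. The operator $\ad N'$ is nilpotent and commutes with $\partial_t$, so a power of $\partial_t$ kills $Y'$. As $\partial_t^p=\partial_t$, it follows that $\partial_tY'=0$ and $[N',Y']=0$. Thus
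\[
Y'=\sum_{j=1}^pc_j(N')^j,\qquad c_j\in K^p .
\]
By Proposition~\ref{normal}(b), $U_{i,i+1}=X_{i,i+1}=0$ for $i\ge1$. Hence \eqref{Y} gives
\begin{equation}\label{c2}
c_1=0,\qquad c_2=Y_{13}=\bar X_{13}-\eps\,\delta\bar U_{13}.
\end{equation}
Row $0$ of \eqref{lax} reads
\begin{equation}\label{row}
\partial_tY_{01}=\eps\,\delta f,\qquad
Y_{0,j-1}=\partial_tY_{0j}+c_{j-1}f\quad(2\le j\le n).
\end{equation}
Starting from $Y_{0n}=0$, we get $Y_{01}=\sum_{j=2}^pc_j\partial_t^{j-1}f$, and so $\eps\,\delta f=\sum_{j=2}^pc_j\partial_t^jf$. Taking components in $K^pt^e$ gives
\begin{equation}\label{flow}
\eps\,\frac{\delta f_e}{f_e}=\sum_{j=2}^pc_je^j\qquad(1\le e\le p-1).
\end{equation}

Suppose that $\eps=0$. The polynomial $\sum_{j=2}^p c_jz^{j-2}$ then has degree at most $p-2$ and has $p-1$ roots, so all $c_j$ vanish. By \eqref{row} and Step 3, $Y=0$. Then $\bar X=0$ by \eqref{Y}, contrary to \eqref{nonzero}.

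Hence $\eps=1$ and $r=p$. Multiply \eqref{flow} by $e^{-2}$ and sum over $e$. The sum $\sum_ee^{j-2}$ is $-1$ for $j=2$ and is $0$ for $3\le j\le p$. Therefore
\begin{equation}\label{c2formula}
c_2=-\sum_{e=1}^{p-1}\frac1{e^2}\,\frac{\delta f_e}{f_e}.
\end{equation}
It remains to show that $c_2=0$.

\subsection*{Step 5: $c_2\in\delta(L)$}
Write $X_{13}=\theta^p$ with $\theta\in\cO_E$. Then $(B_s)_{13}=h^p\theta^p$, and \eqref{CB} gives $(C_s)_{13}=h^{3-2/p}\theta$. As $(C_s)_{12}=U_{12}=0$, the $(1,3)$ entry of \eqref{CU} is
\[
h^{3-2/p}\theta=h^p\theta^p-(\gamma_s-1)U_{13}.
\]
Let $\operatorname{pr}\colon\cO_E\to\cO_{E'}$ be the projection in \eqref{decomps}. It is $\cO_{E'}$-linear and commutes with $\gamma_s$. By \eqref{second}, it sends the right side into $h^p\cO_{E'}$. Since $p\ge3$, we have $3-2/p<p$, so $\operatorname{pr}(\theta)$ has positive valuation. Thus $\bar\theta=\sum_{b=1}^{p-1}s^b\theta_b$ with $\theta_b\in L$. As $\delta$ kills $p$th powers of elements of $L$,
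\[
\bar X_{13}=\sum_{b=1}^{p-1}\sigma^b\theta_b^p
=\delta\Bigl(\sum_{b=1}^{p-1}b^{-1}\sigma^b\theta_b^p\Bigr).
\]
By \eqref{c2}, $c_2\in\delta(L)$.

\subsection*{Step 6: conclusion}
Regard $c_2\,d\sigma/\sigma$ as a rational differential in $\sigma$ over an algebraic closure of $\kappa(t)$. By \eqref{c2formula} it is an $\Fp$-linear combination of logarithmic differentials. So it has the form $\sum_i n_i\,d\sigma/(\sigma-\sigma_i)$, with distinct constants $\sigma_i$ and with $n_i\in\Fp$. By Step 5 it is exact, so its residues $n_i$ all vanish. Hence $c_2=0$, which is \eqref{obstruction}. This proves Theorem~\ref{local}, and with it Theorem~\ref{A}.\qed

\section{Proof of Theorem \ref{B}}\label{secB}

In this section $p$ is any prime, $F=\CC(x,y)$, $G=G_F$ and $V=H^1(G,\Fp)$. Let $n\ge5$ and $m=n-1$. We write $\gr G=\bigoplus_iG_{(i)}/G_{(i+1)}$, and similarly for other profinite groups. This is a graded Lie algebra over $\Fp$.

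\subsection{A consequence of \eqref{kuc}}
Fix a field isomorphism $\CC\cong\CC_p$ and give $F$ the Gauss valuation, with residue field $K=\kappa(s,t)$ as in \S\ref{secred}. Every $a\in F^\times$ is a constant times a unit $a_0$. The formula $\lambda(\chi_a)=\dlog\bar a_0$ defines an $\Fp$-linear map
\[
\lambda\colon V=F^\times/F^{\times p}\longrightarrow\Omega^1_K
\]
to the space of K\"ahler differentials of $K$.

\begin{lem}\label{wedge}
If $\chi\cup\chi'=0$, then $\lambda(\chi)\wedge\lambda(\chi')=0$ in $\Omega^2_K$.
\end{lem}

\begin{proof}
By the Merkurjev--Suslin theorem \cite{MSu}, the kernel of the cup product $V\otimes V\to H^2(G,\Fp)$ is spanned by the tensors $\chi_a\otimes\chi_{1-a}$ with $a\ne0,1$. So it suffices to show that $\lambda(\chi_a)\wedge\lambda(\chi_{1-a})=0$. If one of $a$ and $1-a$ has positive valuation, the other has residue $1$. If $v(a)<0$, then $(1-a)/a$ has residue $-1$, so the two forms are equal. If both are units, both forms are multiples of $d\bar a$.
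\end{proof}

With all tensor products taken over $\Fp$, define
\begin{gather*}
\Lambda\colon V^{\otimes m}\longrightarrow\Omega^1_K\otimes\Omega^2_K\otimes(\Omega^1_K)^{\otimes(m-3)},\\
\chi_1\otimes\dots\otimes\chi_m\longmapsto
\lambda\chi_1\otimes(\lambda\chi_2\wedge\lambda\chi_3)\otimes\lambda\chi_4\otimes\dots\otimes\lambda\chi_m .
\end{gather*}
Consider the Lie monomial
\[
\omega(g_1,\dots,g_m)=[\cdots[\,[[g_1,g_2],[g_3,g_4]],\,g_5],\dots,g_m].
\]
If $\ell\colon\gr_mG\to\Fp$ is a continuous linear form, then $\ell\circ\omega$ is a continuous multilinear form on $\gr_1G$. We regard it as a tensor $\tau_\ell\in V^{\otimes m}$.

\begin{lem}\label{consequence}
If \eqref{kuc} holds, then $\Lambda(\tau_\ell)=0$ for every $\ell$.
\end{lem}

\begin{proof}
A homomorphism $\rho\colon G\to\UU_{m+1}(\Fp)$ maps $G_{(m)}$ into the centre and kills $G_{(m+1)}$. Its corner entry thus defines a linear form $\ell_\rho$ on $\gr_mG$. By \eqref{kuc} these forms have trivial common kernel. By Pontryagin duality they span the continuous dual of $\gr_mG$. So we may assume that $\ell=\ell_\rho$.

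Let $(\chi_1,\dots,\chi_m)$ be the superdiagonal of $\rho$. Expanding $\omega$ as a signed sum of products of matrices shows that $\tau_\ell$ is a signed sum of permutations of $\chi_1\otimes\dots\otimes\chi_m$. If some $\lambda\chi_i$ is zero, then $\Lambda$ kills each of these tensors.

Suppose that no $\lambda\chi_i$ is zero. The existence of $\rho$ implies that $\chi_i\cup\chi_{i+1}=0$ for all $i$. By Lemma~\ref{wedge}, consecutive forms $\lambda\chi_i$ are proportional over $K$, and hence all of them are. So again $\Lambda$ kills each of these tensors.
\end{proof}

We now construct $\ell$ with $\Lambda(\tau_\ell)\ne0$.

\subsection{Five lines}
Let $\mathcal M$ be the complement in $\CC^2$ of the lines
\[
x=0,\quad x=1,\quad y=0,\quad y=1,\quad y=x,
\]
and let $\Pi$ be the profinite completion of $\pi_1(\mathcal M)$. By the Riemann existence theorem, $\Pi$ is a quotient of $G$. The classes of the five meridians form a basis of $\gr_1\Pi$. For a suitable choice of $\zeta$, the dual basis of $W=H^1(\Pi,\Fp)\subseteq V$ consists of the Kummer characters of $x$, $x-1$, $y$, $y-1$ and $y-x$.

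Let $u,e_0,e_1,e_x\in\gr_1\Pi$ be the classes of the meridians of $x=0$, $y=0$, $y=1$ and $y=x$. The local fundamental group at the double point $(0,1)$ is abelian. At the triple point $(0,0)$, a product of the three meridians is central in the local fundamental group. This gives the usual infinitesimal braid relations in $\gr_2\Pi$:
\begin{equation}\label{braid}
[u,e_1]=0,\qquad[u+e_0+e_x,e_0]=[u+e_0+e_x,e_x]=0 .
\end{equation}
Define
\[
\eta_m=\omega(e_0,u,e_1,e_x,e_0,\dots,e_0)-\omega(e_0,e_1,u,e_x,e_0,\dots,e_0)\in\gr_m\Pi .
\]

\begin{lem}\label{eta}
$\eta_m\ne0$.
\end{lem}

\begin{proof}
By \eqref{braid}, $[e_0,u]=[u,e_x]=-[e_0,e_x]$. Hence
\[
\eta_4=[[e_0,u],[e_1,e_x]]-[[e_0,e_1],[u,e_x]]=\bigl[[e_0-e_x,e_1],[e_0,e_x]\bigr],
\]
and $\eta_{j+1}=[\eta_j,e_0]$ for $j\ge4$. Evaluate the resulting expression for $\eta_m$ in the free associative algebra $\Fp\langle e_0,e_1,e_x\rangle$. The word $e_1e_0e_0e_xe_0^{m-4}$ has coefficient $-1$, so the value is nonzero.

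To pass from the free algebra to $\gr\Pi$ we use the standard fibration argument (compare \cite{FR}). The projection $x\colon\mathcal M\to\CC\setminus\{0,1\}$ is a fibre bundle with the continuous section $y=|x|+2$. So $\pi_1(\mathcal M)=R\rtimes Q$, where $R$ is free on meridians of $y=0$, $y=1$ and $y=x$. The group $Q$ acts trivially on $R^{\rm ab}$. Indeed, the winding numbers of $y$, $y-1$ and $y-x$ give a homomorphism $\pi_1(\mathcal M)\to\ZZ^3$ which induces an isomorphism on $R^{\rm ab}$.

Let $I$ be the augmentation ideal of $\Fp[R]$. Let $R$ act on the finite module $\Fp[R]/I^{m+1}$ by left multiplication, and $Q$ by conjugation. This defines an action of $\Pi$ which is trivial on each $I^j/I^{j+1}$. For $g\in\Pi_{(i)}$, the operator $g-1$ therefore raises the $I$-adic filtration by at least $i$. Hence the Lie algebra $\gr\Pi$ acts on
\[
\bigoplus_{j=0}^mI^j/I^{j+1}=\Fp\langle e_0,e_1,e_x\rangle/(\text{terms of degree}>m),
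\]
with $e_0,e_1,e_x$ acting by left multiplication. By the first paragraph, $\eta_m\cdot1\ne0$.
\end{proof}

Choose a linear form $\ell$ on the finite-dimensional space $\gr_m\Pi$ with $\ell(\eta_m)\ne0$, and pull it back to $\gr_mG$. Then $\tau_\ell\in W^{\otimes m}$. By the definition of $\eta_m$, the number $\ell(\eta_m)$ is the value on $\tau_\ell$ of the linear form
\begin{equation}\label{form}
e_0\otimes(u\otimes e_1-e_1\otimes u)\otimes e_x\otimes e_0^{\otimes(m-4)}
\end{equation}
on $W^{\otimes m}$. We claim that this form factors through $\Lambda|_{W^{\otimes m}}$.

The map $\lambda$ sends our basis of $W$ to
\[
\dlog t,\quad\dlog(t-1),\quad\dlog s,\quad\dlog(s-1),\quad\dlog(s-t).
\]
These forms have poles along five distinct affine lines, so they are linearly independent over $\Fp$. Thus every linear form on $W$ factors through $\lambda|_W$. Only the lines $t=0$ and $s=1$ pass through the point $(t,s)=(0,1)$. So, for $\chi,\chi'\in W$, the function
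\[
\frac{\lambda\chi\wedge\lambda\chi'}{\dlog t\wedge\dlog(s-1)}
\]
is regular at this point, with value $\chi(u)\chi'(e_1)-\chi(e_1)\chi'(u)$. Hence $u\otimes e_1-e_1\otimes u$ factors through $\lambda\wedge\lambda\colon W\otimes W\to\Omega^2_K$. Taking tensor products proves the claim.

Since \eqref{form} is nonzero on $\tau_\ell$, we conclude that $\Lambda(\tau_\ell)\ne0$. By Lemma~\ref{consequence}, \eqref{kuc} fails. This proves Theorem~\ref{B}.\qed

\begin{thebibliography}{99}

\bibitem{BK} S. Bloch and K. Kato, \emph{$p$-adic \'etale cohomology}, Publ. Math. IH\'ES 63 (1986).

\bibitem{Ch} A. Chapman, \emph{Linkage of sets of cyclic algebras}, arXiv:2104.08349.

\bibitem{CT} A. Chapman and J.-P. Tignol, \emph{Linkage of Pfister forms over $\CC(x_1,\dots,x_n)$}, Ann. K-Theory 4 (2019).

\bibitem{Dw} W. G. Dwyer, \emph{Homology, Massey products and maps between groups}, J. Pure Appl. Algebra 6 (1975), 177--190.

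\bibitem{Ef14} I. Efrat, \emph{The Zassenhaus filtration, Massey products, and representations of profinite groups}, Adv. Math. 263 (2014), 389--411.

\bibitem{Ef21} I. Efrat, \emph{The kernel generating condition and absolute Galois groups}, arXiv preprint, June 2021.

\bibitem{EMa} I. Efrat and E. Matzri, \emph{Triple Massey products and absolute Galois groups}, J. Eur. Math. Soc. 19 (2017).

\bibitem{EMi} I. Efrat and J. Min\'a\v c, \emph{Galois groups and cohomological functors}, Trans. Amer. Math. Soc. 369 (2017), 2697--2720.

\bibitem{FR} M. Falk and R. Randell, \emph{The lower central series of a fiber-type arrangement}, Invent. Math. 82 (1985).

\bibitem{Fo} J.-M. Fontaine, \emph{Repr\'esentations $p$-adiques des corps locaux I}, The Grothendieck Festschrift II, Birkh\"auser, 1990.

\bibitem{Go} A. B. Goncharov, \emph{Polylogarithms and motivic Galois groups}, Motives, Proc. Sympos. Pure Math. 55, Part 2, Amer. Math. Soc., 1994.

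\bibitem{GMT} P. Guillot, J. Min\'a\v c and A. Topaz, \emph{Four-fold Massey products in Galois cohomology}, with an appendix by O. Wittenberg, Compos. Math. 154 (2018).

\bibitem{HaW} Y. Harpaz and O. Wittenberg, \emph{The Massey vanishing conjecture for number fields}, Duke Math. J. 172 (2023).

\bibitem{HoW} M. J. Hopkins and K. G. Wickelgren, \emph{Splitting varieties for triple Massey products}, J. Pure Appl. Algebra 219 (2015).

\bibitem{KL} K. S. Kedlaya and R. Liu, \emph{Relative $p$-adic Hodge theory: foundations}, Ast\'erisque 371 (2015).

\bibitem{Ma} E. Matzri, \emph{Triple Massey products in Galois cohomology}, preprint, 2014.

\bibitem{MS4} A. Merkurjev and F. Scavia, \emph{The Massey vanishing conjecture for fourfold Massey products modulo $2$}, Ann. Sci. \'Ec. Norm. Sup\'er. (2025).

\bibitem{MSnf} A. Merkurjev and F. Scavia, \emph{Non-formality of Galois cohomology modulo all primes}, Compos. Math. (2025).

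\bibitem{MSu} A. S. Merkurjev and A. A. Suslin, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982), 1011--1046.

\bibitem{MSp} J. Min\'a\v c and M. Spira, \emph{Witt rings and Galois groups}, Ann. of Math. 144 (1996), 35--60.

\bibitem{MT15} J. Min\'a\v c and N. D. T\^an, \emph{The kernel unipotent conjecture and the vanishing of Massey products for odd rigid fields}, with an appendix by I. Efrat, J. Min\'a\v c and N. D. T\^an, Adv. Math. 273 (2015), 242--270.

\bibitem{MT16} J. Min\'a\v c and N. D. T\^an, \emph{Triple Massey products vanish over all fields}, J. Lond. Math. Soc. 94 (2016), 909--932.

\bibitem{MT17} J. Min\'a\v c and N. D. T\^an, \emph{Triple Massey products and Galois theory}, J. Eur. Math. Soc. 19 (2017), 255--284.

\bibitem{MTT} J. Min\'a\v c, N. D. T\^an and N. T. Tr\`a, \emph{Zassenhaus filtrations as intersections}, arXiv:2510.20133.

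\bibitem{PS} A. P\'al and E. Szab\'o, \emph{The strong Massey vanishing conjecture for fields with virtual cohomological dimension at most $1$}, arXiv:1811.06192.

\bibitem{Qu} C. Quadrelli, \emph{Massey products in Galois cohomology and the elementary type conjecture}, J. Number Theory (2024).

\bibitem{Sca} F. Scavia, \emph{The lifting problem for Galois representations of global fields}, arXiv:2611.17255.

\bibitem{Sch} P. Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES 116 (2012), 245--313.

\end{thebibliography}

\end{document}
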